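\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Lo}{\mathbb{L}}
\newcommand{\Ek}{\mathbb{E}^3(\kappa,\tau)}
\newcommand{\PSL}{\widetilde{\rm PSL}_2(\R)}
\newcommand{\Nil}{{\rm Nil}_3}
\newcommand{\esc}[2]{\langle #1,#2\rangle}
\newcommand{\zb}{\bar z}
\newcommand{\ep}{\varepsilon}

\newtheorem{teo}{Theorem}
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defi}[teo]{Definition}
\numberwithin{equation}{section}

\title{\bf Locally univalent functions and the Bernstein problem for subcritical constant mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the complete vertical graphs of subcritical constant mean curvature in $\Hy^2\times\R$ and $\PSL$, apart from the classical case of minimal graphs in $\Hy^2\times\R$. They correspond bijectively to the locally univalent holomorphic functions on the disk or the plane, other than $z$ and $e^z$. We characterize the entire graphs among them. Those of bounded slope are parametrized by the Bloch functions. We also prove that the complete graphs of quadratic area growth are exactly the ideal Scherk graphs. The proofs rest on a duality with surfaces of constant curvature in $\Hy^3$ and on a harmonic Gauss map.
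\end{abstract}

\section{Introduction}

One of the central results on constant mean curvature (CMC) surfaces in homogeneous $3$-manifolds is the solution of the Bernstein problem in Heisenberg space by Fern\'andez and Mira \cite{FeMi2}. They showed that every holomorphic quadratic differential on $\D$, and every nonzero one on $\C$, is the Abresch--Rosenberg differential \cite{AbRo} of a $2$-parameter family of entire minimal graphs in $\Nil$, and that there are no other such graphs. Together with \cite{HRS,DaHa}, this describes the entire graphs of \emph{critical} mean curvature, $4H^2+\kappa=0$, in the spaces $\Ek$ with $4$-dimensional isometry group. The problem of classifying the entire CMC graphs in these geometries is posed in general in \cite{FeMi3}.

Above the critical value there are no complete graphs, except for the slices of $\mathbb S^2\times\R$ \cite{MaRo}. The aim of this paper is to treat the remaining range, the \emph{subcritical} one $4H^2+\kappa<0$. It consists of the graphs with $|H|<1/2$ in $\Hy^2\times\R$ and of their analogues in $\PSL$, among them all the minimal graphs of that space. We leave aside the minimal graphs of $\Hy^2\times\R$, whose projections are harmonic maps and which have long been studied by that means \cite{HST,CoRo}.

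We begin with the terminology. Throughout the paper $4H^2+\kappa<0$ and $(H,\tau)\neq(0,0)$. We rescale the metric so that $\kappa-4\tau^2=-1$, and we put
\begin{equation}\label{const}
c=\sqrt{-4H^2-\kappa},\qquad \alpha=2\sqrt{H^2+\tau^2},\qquad e^{i\theta}=\frac{2(H+i\tau)}{\alpha}.
\end{equation}
Then $c,\alpha\in(0,1)$ and $c^2+\alpha^2=1$. A \emph{complete $H$-graph} is a connected complete surface that is transversal to the fibers of $\pi:\Ek\to\Hy^2(\kappa)$ and has mean curvature $H$ for the upward normal. By a theorem of Manzano and Rodr\'iguez \cite{MaRo}, it is the graph of a function on a simply connected domain $\Omega$. The boundary of $\Omega$ consists of complete curves of curvature $\pm2H$, along each of which the function tends to $+\infty$ or to $-\infty$. The graph is \emph{entire} if $\Omega=\Hy^2(\kappa)$. \emph{Congruences} are the isometries that preserve the orientations of the base and of the fibers.

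Many subcritical examples have been obtained by solving Dirichlet problems. The best known non-entire ones are the \emph{ideal Scherk graphs} \cite{CoRo,FoMe,Mel}. They are defined on ideal polygons with finitely many sides, where they take the values $+\infty$ and $-\infty$ alternately. As far as we know, no classification was available. The argument of \cite{FeMi2} uses a harmonic Gauss map into $\Hy^2$, and such a map had been found for critical mean curvature \cite{FeMi1,DFM}, but not in the present range.

Our classifying objects are the \emph{locally univalent functions}: holomorphic maps $\varphi:S\to\C$ with $\varphi'\neq0$, where $S=\D$ or $\C$. Thus $\varphi'=e^F$, where $F$ is an arbitrary holomorphic function. We call $\varphi_1$ and $\varphi_2$ \emph{equivalent} if $\varphi_2\circ\Psi=a\varphi_1+b$ for a biholomorphism $\Psi$ and constants $a\ne0$, $b$. The functions equivalent to $z$ or to $e^z$ on $\C$ are called \emph{exceptional}. We write $\delta(w)$ for the radius of the largest disk centered at $\varphi(w)$ on which the branch of $\varphi^{-1}$ through $w$ is defined.

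Every non-exceptional $\varphi$ is the hyperbolic Gauss map of a canonical locally convex surface in $\Hy^3$ of extrinsic curvature $c^2$ (Theorem \ref{th:LS} below). Let ${\rm I}$, $B$ and $J$ be its metric, its shape operator and its rotation by $\pi/2$.

\begin{teo}[Main Theorem]\label{th:main}
Every non-exceptional locally univalent function $\varphi:S\to\C$ determines a complete $H$-graph $\Sigma_\varphi$ in $\Ek$. Conversely, every complete $H$-graph is congruent to some $\Sigma_\varphi$, and $\varphi$ is unique up to equivalence. Moreover:
\begin{enumerate}
\item $\Sigma_\varphi$ is bi-Lipschitz to $(S,|d\varphi|^2/\delta^2)$, with a constant that depends only on $c$. In particular, it has the conformal type of $S$.
\item $\Sigma_\varphi$ is entire if and only if the metric ${\rm I}\big((HB+c\tau J)\,\cdot\,,(HB+c\tau J)\,\cdot\,\big)$ is complete.
\end{enumerate}
\end{teo}

The moduli space of complete graphs is therefore the same for all the values of $(H,\kappa,\tau)$ under consideration. For $H=0$, item 2 says that the entire minimal graphs of $\PSL$ correspond to the isometric immersions into $\Hy^3$ of a hyperbolic plane of curvature $-4\tau^2$, together with a value omitted by the Gauss map.

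The criterion in item 2 involves the surface in $\Hy^3$, and we do not have a closed formula for it in terms of $\varphi$ in general. We do obtain one in two basic cases. First, $\Sigma_\varphi$ is an entire graph of bounded slope exactly when $\log\varphi'$ is a Bloch function on $\D$. For instance, every simply connected proper subdomain of $\C$ yields such a graph. Second, $\Sigma_\varphi$ is an ideal Scherk graph exactly when $\log\varphi'$ is a polynomial on $\C$, and these are the only complete graphs of quadratic area growth. This confirms an expectation recently formulated by Manzano \cite{Man}.

Unlike in the critical case, the Abresch--Rosenberg differential is not a free datum. For example, $z\,dz^2$ on $\C$ is not the differential of any complete subcritical graph.

The proof has three ingredients. The first is a Gauss map into $\Hy^2$ that is harmonic on every complete graph and stays at bounded distance from the projection. It extends the maps of \cite{FeMi1,DFM}. The second is a conformal duality with spacelike CMC surfaces of de Sitter space, and through them with surfaces of constant curvature in $\Hy^3$. It takes the place of the passage to $\Lo^3$ in \cite{FeMi2}, and it differs from the Calabi-type duality of \cite{Lee}, whose target is not a space form in this range. These two constructions are, to our knowledge, new. The third ingredient is the solution by Labourie \cite{Lab} and Smith \cite{Smi} of the asymptotic Plateau problem in $\Hy^3$, which supplies existence and uniqueness on the dual side.

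Section \ref{sec:setup} develops the Gauss map and the duality, and constructs the surfaces $\Sigma_\varphi$. Section \ref{sec:main} proves Theorem \ref{th:main}. Section \ref{sec:further} deals with bounded slope, quadratic area growth and the Abresch--Rosenberg differential.

\section{Setup: the canonical examples}\label{sec:setup}

\subsection*{Surfaces in homogeneous $3$-spaces}

Let $\xi$ be the unit vertical Killing field of $\Ek$, so that $\overline\nabla_Y\xi=\tau\,Y\times\xi$. Consider a conformal immersion $X:\Sigma\to\Ek$ with constant mean curvature $H$, unit normal $\eta$ and metric $g=\lambda|dz|^2$. As in \cite{FeMi2,FeMi3}, we set
$$\nu=\esc{\eta}{\xi},\qquad A=\esc{\xi}{X_z},\qquad p=-\esc{X_z}{\overline\nabla_{X_z}\eta}.$$
These data satisfy
\begin{equation}\label{daniel}
\begin{gathered}
4|A|^2=\lambda(1-\nu^2),\qquad A_{\zb}=\tfrac12(H+i\tau)\lambda\nu,\qquad \nu_z=-(H-i\tau)A-\frac{2p\bar A}{\lambda},\\
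A_z=(\log\lambda)_zA+\nu p,\qquad p_{\zb}=-\tfrac12\lambda\nu A .
\end{gathered}
\end{equation}
The first two equations show that $A$ cannot vanish on an open set. Where $A\ne0$, the identity $A_{z\zb}=A_{\zb z}$ gives the Gauss equation $K=H^2+\tau^2-4|p|^2/\lambda^2-\nu^2$. So, by Daniel's theorem \cite{Dan} (see \cite{FeMi3} for this formulation), every solution of \eqref{daniel} on a simply connected Riemann surface comes from an immersion, which is unique up to congruence.

\subsection*{The Abresch--Rosenberg differential}

This is the quadratic differential $Q\,dz^2$ with $Q=2(H+i\tau)p+A^2$. Put $A_0=e^{-i\theta}A$ and $Q_0=e^{-2i\theta}Q$, which amounts to passing to the sister surface in $\Hy^2\times\R$ \cite{Dan}. Then $e^{-i\theta}p=(Q_0-A_0^2)/\alpha$, and \eqref{daniel} is equivalent to the holomorphicity of $Q_0$ together with
\begin{align}
4|A_0|^2&=\lambda(1-\nu^2),\label{E1}\\
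(A_0)_{\zb}&=\tfrac14\alpha\lambda\nu,\label{E2}\\
-\alpha\nu_z&=\tfrac12(\nu^2-c^2)A_0+\frac{2Q_0\bar A_0}{\lambda},\label{E3}\\
(A_0)_z&=(\log\lambda)_zA_0+\frac{\nu(Q_0-A_0^2)}{\alpha}.\label{E4}
\end{align}
If $\Sigma$ is simply connected, \eqref{E2} provides a real function $h$ with $h_z=A_0$. It satisfies
\begin{equation}\label{eqh}
|\nabla h|^2=1-\nu^2,\qquad \Delta h=\alpha\nu,
\end{equation}
and it is the height function when $\tau=0$ and $H>0$.

For surfaces with $\nu>-c$ we will use the quantities
\begin{equation}\label{sigma}
\sigma=(\nu+c)^2\lambda,\qquad \ep=\frac{4|Q|}{\sigma},\qquad \chi=\frac{1+c\nu}{\nu+c}.
\end{equation}
The map $\nu\mapsto\chi$ is a bijection from $(-c,1]$ onto $[1,\infty)$, and
\begin{equation}\label{chi}
\chi-c=\frac{\alpha^2}{\nu+c},\qquad 1-c\chi=\frac{\alpha^2\nu}{\nu+c},\qquad \chi^2-1=\frac{\alpha^2(1-\nu^2)}{(\nu+c)^2}.
\end{equation}

\subsection*{The subcritical Gauss map}

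Regard $\Hy^2(\kappa)$ as the upper sheet of $\{\esc xx=1/\kappa\}$ in $\Lo^3$, and let $\Hy^2$ be the unit hyperboloid. Write $\mathbf x=\sqrt{-\kappa}\;\pi\circ X:\Sigma\to\Hy^2$. We identify horizontal vectors of $\Ek$ with vectors of $\Lo^3$ by means of $d\pi$. If $\nu>-c$ and $\eta^h=\eta-\nu\xi$, we define
\begin{equation}\label{gauss}
G=\frac{1}{\nu+c}\Big((1+c\nu)\,\mathbf x+\frac{2}{\sqrt{-\kappa}}\,\big(H\eta^h-c\tau\,\xi\times\eta^h\big)\Big).
\end{equation}
Since $4(H^2+c^2\tau^2)=-\kappa\alpha^2$, it follows from \eqref{chi} that $G$ takes values in $\Hy^2$ and that $\cosh{\rm dist}(G,\mathbf x)=\chi$. In particular,
\begin{equation}\label{bounded}
\cosh{\rm dist}(G,\mathbf x)<1/c\qquad\text{wherever }\nu>0.
\end{equation}
For $c=\tau=0$, formula \eqref{gauss} gives the hyperbolic Gauss map of \cite{FeMi1}.

\begin{pro}\label{pro:gauss}
The map $G$ satisfies
\begin{equation}\label{dG}
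\esc{dG}{dG}=-Q\,dz^2+\Big(\frac\sigma4+\frac{4|Q|^2}{\sigma}\Big)|dz|^2-\bar Q\,d\zb^2 .
\end{equation}
Hence $G$ is a harmonic local diffeomorphism on the set where $\ep\neq1$.
\end{pro}

\begin{proof}
By continuity we may work where $\mu:=\sqrt{1-\nu^2}>0$. Write $\eta=\nu\xi+\mu e_1$ and $e_2=\xi\times e_1$. Then $E_1=\mu\xi-\nu e_1$ and $E_2=\eta\times E_1=-e_2$ form a positive orthonormal frame of $\Sigma$. Let $\omega^1,\omega^2$ be the dual coframe and $(a_{ij})$ the second fundamental form. We have
$$d\mathbf x=-\sqrt{-\kappa}\,(\nu\omega^1e_1+\omega^2e_2),\qquad d\nu=-\mu\big(a_{11}\omega^1+(a_{12}+\tau)\omega^2\big).$$
If $\varpi$ is the connection form of $(e_1,e_2)$ in the base, then $\esc{\overline\nabla e_1}{e_2}=\varpi-\tau\mu\omega^1$. Also $\esc{\overline\nabla\xi}{e_2}=\tau\nu\omega^1$. Computing $\esc{\overline\nabla\eta}{e_2}=a_{12}\omega^1+a_{22}\omega^2$, we get
$$\mu\varpi=\big(a_{12}+\tau(1-2\nu^2)\big)\omega^1+a_{22}\omega^2 .$$

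Put $k_1=2H/\alpha$ and $k_2=-2c\tau/\alpha$. The vector $E=(k_1e_1+k_2e_2)/\sqrt{-\kappa}$ is unitary, and $G=\cosh t\;\mathbf x+\sinh t\;E$ with $\cosh t=\chi$ and $\sinh t=\alpha\mu/(\nu+c)$. Let $E^\perp=\xi\times E$. In the orthonormal frame $(\sinh t\;\mathbf x+\cosh t\;E,\,E^\perp)$, the components of $dG$ are
$$\vartheta^1=dt+\esc{d\mathbf x}{E},\qquad \vartheta^2=\cosh t\,\esc{d\mathbf x}{E^\perp}+\sinh t\;\varpi .$$
Since $dt=-\alpha\,d\nu/(\mu(\nu+c))$, this gives
\begin{align*}
(\nu+c)\vartheta^1&=\big(\alpha a_{11}-k_1\nu(\nu+c)\big)\omega^1+\big(\alpha(a_{12}+\tau)-k_2(\nu+c)\big)\omega^2,\\
(\nu+c)\vartheta^2&=\big(\alpha(a_{12}+\tau-2\tau\nu^2)+k_2\nu(1+c\nu)\big)\omega^1+\big(\alpha a_{22}-k_1(1+c\nu)\big)\omega^2 .
\end{align*}
Set $\omega=\omega^1+i\omega^2$. Using $a_{11}+a_{22}=2H$ and $\alpha^2+c^2=1$, we obtain
$$2(\nu+c)(\vartheta^1+i\vartheta^2)=-e^{i\theta}(\nu+c)^2\,\omega+\big(\alpha(a_{11}-a_{22}+2ia_{12})+e^{i\theta}\mu^2\big)\,\bar\omega .$$
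Choose $z$ so that $\omega=\sqrt\lambda\,dz$ at the given point. There $4p=\lambda(a_{11}-a_{22}-2ia_{12})$ and $4A^2=\lambda\mu^2$, so the coefficient of $\bar\omega$ is $4e^{i\theta}\bar Q/\lambda$. Therefore
$$\vartheta^1+i\vartheta^2=-e^{i\theta}\Big(\frac{\sqrt\sigma}{2}\,dz-\frac{2\bar Q}{\sqrt\sigma}\,d\zb\Big),$$
which proves \eqref{dG}. Finally, a local diffeomorphism between surfaces with holomorphic Hopf differential is harmonic.
\end{proof}

\subsection*{The dual surface in de Sitter space}

Let $\Hy^3$ and $\mathbb S^3_1$ be the usual quadrics of $\Lo^4$, and put $m=(1+c^2)/(2c)$. Consider a conformal spacelike immersion $P:\Sigma\to\mathbb S_1^3$ with metric $\Lambda|dz|^2$, future unit normal $M$ and constant mean curvature $m$. Its structure equations are
\begin{equation}\label{struct}
P_{zz}=(\log\Lambda)_zP_z+qM,\qquad P_{z\zb}=\frac\Lambda2(mM-P),\qquad M_z=mP_z+\frac{2q}{\Lambda}P_{\zb}.
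\end{equation}
They are integrable exactly when $q$ is holomorphic and
\begin{equation}\label{gaussdS}
(\log\Lambda)_{z\zb}=\frac\Lambda2(m^2-1)-\frac{2|q|^2}{\Lambda}.
\end{equation}

\begin{teo}[Duality]\label{th:dual}
Let $\Sigma$ be a simply connected Riemann surface. There is a bijection between:
\begin{enumerate}
\item the conformal immersions $X:\Sigma\to\Ek$ with mean curvature $H$ and $\nu>-c$, up to congruence;
\item the pairs $(P,[\ell])$, up to time-preserving isometries of $\Lo^4$, where $P$ is as above and $[\ell]$ is the direction of a future null vector with $\esc P\ell<0$ on $\Sigma$.
\end{enumerate}
It is given by
\begin{equation}\label{dict}
\Lambda=\frac{c^2\sigma}{\alpha^4},\qquad q=\frac{cQ_0}{\alpha^2},\qquad -\esc P\ell=e^{ch/\alpha},\qquad \frac{\esc M\ell}{\esc P\ell}=\chi .
\end{equation}
In particular,
\begin{equation}\label{sinh}
(\log\sigma)_{z\zb}=\frac\sigma8-\frac{2|Q|^2}{\sigma}.
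\end{equation}
\end{teo}

\begin{proof}
Put $r=e^{ch/\alpha}$ and $s=\chi r$, and let $\Lambda,q$ be as in \eqref{dict}. We claim that \eqref{E1}--\eqref{E4} are equivalent to the system
\begin{align}
4|r_z|^2&=\Lambda(s^2-r^2),\label{L1}\\
r_{z\zb}&=\tfrac12\Lambda(ms-r),\label{L2}\\
s_z&=mr_z+(2q/\Lambda)\,r_{\zb},\label{L3}\\
r_{zz}&=(\log\Lambda)_zr_z+qs.\label{L4}
\end{align}
We have $r_z=(c/\alpha)A_0r$. By \eqref{chi}, equation \eqref{L1} is \eqref{E1}. Given this, \eqref{L2} reads
$$\frac c\alpha(A_0)_{\zb}=\frac\Lambda4(2m\chi-1-\chi^2)=\frac{\Lambda}{4c}(\chi-c)(1-c\chi)=\frac{c\lambda\nu}{4},$$
which is \eqref{E2}. Equation \eqref{L3} reads $\chi_z=(c/\alpha)\big((m-\chi)A_0+(2q/\Lambda)\bar A_0\big)$. This is \eqref{E3}, because
$$\chi_z=-\frac{\alpha^2\nu_z}{(\nu+c)^2},\qquad m-\chi=\frac{\alpha^2(\nu-c)}{2c(\nu+c)},\qquad \frac{2q}{\Lambda}=\frac{2\alpha^2Q_0}{c\lambda(\nu+c)^2}.$$
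Equation \eqref{L4} reads $(A_0)_z=(\log\Lambda)_zA_0+(\chi Q_0-cA_0^2)/\alpha$. By \eqref{E1} and \eqref{E3},
$$(\log\Lambda)_zA_0=(\log\lambda)_zA_0-\frac1\alpha\Big((\nu-c)A_0^2+\frac{1-\nu^2}{\nu+c}\,Q_0\Big).$$
Since $\chi-(1-\nu^2)/(\nu+c)=\nu$, equation \eqref{L4} is \eqref{E4}. This proves the claim.

Suppose that $X$ is given. Then $q$ is holomorphic. Computing $r_{zz\zb}$ from \eqref{L2} and from \eqref{L4}, and using \eqref{L3}, we get \eqref{gaussdS} on the dense set where $r_z\neq0$, hence everywhere. This is \eqref{sinh}, and it provides $P$. By \eqref{L2}--\eqref{L4}, the pair $(r,s)$ solves the same linear system \eqref{struct} as the coordinates of $(P,M)$. So there is a constant vector $\ell$ with $r=-\esc P\ell$ and $s=-\esc M\ell$. Expanding $\ell$ in the moving frame gives
$$\esc\ell\ell=r^2-s^2+4|r_z|^2/\Lambda.$$
Thus $\ell$ is null by \eqref{L1}, and it is future-pointing because $s>0$. Adding a constant to $h$ only rescales $\ell$.

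Conversely, given $(P,\ell)$, the positive functions $r=-\esc P\ell$ and $s=-\esc M\ell$ satisfy \eqref{L1}--\eqref{L4}, and $s\ge r$. So \eqref{dict} and \eqref{sigma} define $\nu\in(-c,1]$, $\lambda$, $h$ and a holomorphic $Q_0$, which solve \eqref{E1}--\eqref{E4}. These data determine $X$. The two constructions are inverse to each other.
\end{proof}

\subsection*{Surfaces of constant curvature in $\Hy^3$}

Let $f:S\to\Hy^3$ be an immersion with unit normal $n$ and metric ${\rm I}$. Define $B$ by $dn=df\circ B$, and let ${\rm III}=\esc{dn}{dn}$. For $k\in(0,1)$, we call $f$ a \emph{$k$-surface} if $B$ is positive definite, $\det B=k$, and the metric ${\rm I}+{\rm III}$ is complete. Its \emph{hyperbolic Gauss map} $[f+n]:S\to\partial_\infty\Hy^3\equiv\overline\C$ is a local diffeomorphism.

\begin{teo}[\cite{Lab,Smi}]\label{th:LS}
Let $k\in(0,1)$, let $S$ be a simply connected Riemann surface, and let $\varphi:S\to\overline\C$ be a local biholomorphism. Assume that $\varphi$ is not a covering map onto $\overline\C$ minus zero, one or two points. Then there is a unique $k$-surface $f:S\to\Hy^3$ whose hyperbolic Gauss map is $\varphi$.
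\end{teo}

We take $k=c^2$. The link with de Sitter space is Bonnet's classical construction of parallel surfaces:
\begin{equation}\label{bonnet}
P=\frac{n+cf}{\alpha},\quad M=\frac{f+cn}{\alpha},\qquad\text{equivalently}\qquad f=\frac{M-cP}{\alpha},\quad n=\frac{P-cM}{\alpha}.
\end{equation}
If $f$ is a $c^2$-surface, then $\alpha\,dP=df\circ(B+c)$. So $P$ is a complete spacelike immersion with normal $M$. Its shape operator $(1+cB)(B+c)^{-1}$ has trace $2m$, because $\det B=c^2$.

Conversely, let $P$ satisfy \eqref{struct}, with $\Lambda$ and $q$ written as in \eqref{dict}. Choose $z=x+iy$ so that $Q_0\geq0$ at a given point. There $2q/\Lambda=\alpha^2\ep/(2c)$, and so
\begin{equation}\label{eigen}
\begin{aligned}
f_x&=\frac{\alpha}{2c}(1+\ep)P_x,\qquad & f_y&=\frac{\alpha}{2c}(1-\ep)P_y,\\
n_x&=\frac\alpha2(1-\ep)P_x, & n_y&=\frac\alpha2(1+\ep)P_y .
\end{aligned}
\end{equation}
Hence $f$ is a $c^2$-surface whenever $P$ is complete and $\ep<1$.

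For a future null vector $\ell$, put $\rho=-\esc f\ell>0$. By \eqref{chi} and \eqref{bonnet}, the last equation of \eqref{dict} is equivalent to
\begin{equation}\label{angle}
\nu=-\esc n\ell/\rho,
\end{equation}
and then $-\esc P\ell=\rho(\nu+c)/\alpha$. So the angle function of $X$ is the cosine of the angle between $-n$ and the geodesic ray from $f$ to $[\ell]$. The next lemma translates the condition of being a graph.

\begin{lem}\label{lem:omit}
Let $f$ be a $k$-surface and define $\nu$ by \eqref{angle}. Then $\nu>0$ everywhere if and only if the hyperbolic Gauss map of $f$ omits $[\ell]$.
\end{lem}

\begin{proof}
Write $\ell/\rho=f-\nu n+df(W)$, where $W$ is a tangent field and $|W|^2=1-\nu^2$. Then $[f+n]=[\ell]$ exactly where $\nu=-1$. This proves one implication.

Suppose now that $\nu>-1$ everywhere and that $\nu(x_0)\le0$. Differentiating $\rho$ and $\rho\nu$ gives $d\nu(Y)=-{\rm I}(W,(B-\nu)Y)$. The field $Y=(B-\nu)^{-1}W/|W|$ is defined near $\{\nu\le0\}$ and satisfies $d\nu(Y)=-\sqrt{1-\nu^2}$. Along its integral curve from $x_0$ we thus have $\nu=-\sin(t+t_0)$, with $0\le t_0<\pi/2$. Where $\nu<0$ we have $|Y|\le1/|\nu|$ and $|BY|\le1$. So the curve has finite length for the complete metric ${\rm I}+{\rm III}$ as long as $t<\pi/2-t_0$. It is therefore defined up to that time, and it converges to a point where $\nu=-1$. This is a contradiction.
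\end{proof}

\subsection*{The canonical examples}

Let $\varphi:S\to\C$ be a non-exceptional locally univalent function. It satisfies the hypothesis of Theorem \ref{th:LS}, so it is the Gauss map of a unique $c^2$-surface $f$. Take $[\ell]=\infty$. By Lemma \ref{lem:omit}, the function \eqref{angle} is positive, and so $\esc P\ell<0$ for the surface $P$ in \eqref{bonnet}.

Let $\Sigma$ be the oriented surface $S$ with the conformal structure induced by $P$. Theorem \ref{th:dual} gives an immersion $X:\Sigma\to\Ek$ with mean curvature $H$ and $\nu>0$. It is complete, because $P$ is complete and $\sigma\le4\lambda$. So it is a complete $H$-graph.

\begin{defi}
The graph just constructed is the \emph{canonical example} $\Sigma_\varphi$.
\end{defi}

The affine maps of $\C$ are induced by the positive isometries of $\Hy^3$ that fix $\infty$. So, by the uniqueness in Theorem \ref{th:LS}, equivalent functions give congruent examples.

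\section{Solution to the Bernstein problem}\label{sec:main}

In this section $X:\Sigma\to\Ek$ is an arbitrary complete $H$-graph. Recall that $\Sigma$ is simply connected. Let $(P,[\ell])$ be its dual, and define $f,n$ by \eqref{bonnet}. We write $a\asymp b$ when $a/b$ is bounded above and below by positive constants that depend only on $c$.

\begin{lem}\label{lem:strict}
We have $\ep<1$ on $\Sigma$. Consequently $f$ is a $c^2$-surface, and $G$ is a harmonic local diffeomorphism.
\end{lem}

\begin{proof}
The metric $\sigma|dz|^2$ is complete, since $\sigma\ge c^2\lambda$. By \eqref{sinh} its curvature is $-(1-\ep^2)/4$. Moreover, \eqref{sinh} is the Gauss equation of a spacelike surface of mean curvature $1/2$ in $\Lo^3$. Complete surfaces of this kind have nonpositive curvature \cite{ChYa,Wan}, so $\ep\le1$. Away from the zeros of $Q$ we have $\Delta_\sigma\log\ep=(\ep^2-1)/2$. By the strong maximum principle, either $\ep<1$ or $\ep\equiv1$.

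In the second case $|Q||dz|^2$ is a complete flat metric. We may then assume that $\Sigma=\C$ and that $Q_0$ and $\Lambda$ are positive constants, with $2q=(m-c)\Lambda$. From \eqref{struct} and \eqref{eigen},
$$n_y=\alpha P_y,\qquad P_{yy}=-2qM+\Lambda(mM-P)=-\alpha\Lambda n .$$
So the positive function $\rho\nu=-\esc n\ell$ solves $u_{yy}=-\alpha^2\Lambda u$ on a whole line, which is impossible.
\end{proof}

By Lemma \ref{lem:omit}, the Gauss map of $f$ omits $[\ell]$. Choose a null vector $\ell'$ with $\esc\ell{\ell'}=-1$, and identify $\{\ell,\ell'\}^\perp$ with $\C$. We can then write
\begin{equation}\label{phi}
f+n=\rho(1+\nu)\big(\ell'+\varphi+\tfrac12|\varphi|^2\ell\big)
\end{equation}
for a local diffeomorphism $\varphi:\Sigma\to\C$. After a reflection if necessary, $\varphi$ preserves the orientation. Let $S$ denote $\Sigma$ with the complex structure that makes $\varphi$ holomorphic. Then $S$ is $\D$ or $\C$, and the equivalence class of $\varphi:S\to\C$ depends only on the congruence class of the graph.

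The metric
$$\hat g=\esc{d(f+n)}{d(f+n)}={\rm I}\big((1+B)\,\cdot\,,(1+B)\,\cdot\,\big)=\rho^2(1+\nu)^2|d\varphi|^2$$
is conformal on $S$. Since $1+B$ is a Codazzi tensor, the curvature of $\hat g$ is $(c^2-1)/\det(1+B)$, which is negative. As $B>0$ and $0<\nu\le1$, we have
\begin{equation}\label{compare}
g\asymp\sigma|dz|^2\asymp\hat g\asymp e^{2ch/\alpha}|d\varphi|^2 .
\end{equation}
The next result reads the size of the graph directly from $\varphi$.

\begin{pro}\label{pro:delta}
We have $\delta\asymp e^{-ch/\alpha}$, and hence $g\asymp|d\varphi|^2/\delta^2$. Moreover, $\varphi$ is not exceptional.
\end{pro}

\begin{proof}
The number $\delta(x)$ is the infimum of the $|d\varphi|$-lengths of the divergent curves that start at $x$. Any such curve has infinite $g$-length, and $|\nabla h|\le1$. By \eqref{compare}, its $|d\varphi|$-length is at least a constant times
$$\int_0^\infty e^{-c(h(x)+t)/\alpha}\,dt=\frac\alpha c\,e^{-ch(x)/\alpha}.$$

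For the opposite bound, put $U=e^h$. By \eqref{eqh}, $\Delta U=(\alpha\nu+1-\nu^2)U\ge\alpha U$. So $\Delta_\sigma U\ge\alpha U/4$. The metric $\sigma|dz|^2$ is complete and simply connected, with curvature in $[-1/4,0)$. If $t$ is its distance function to $x$, the function $\psi=\cosh(\alpha t/4)$ is smooth. The Laplacian comparison $\Delta_\sigma t\le\frac12\coth(t/2)$ gives
$$\Delta_\sigma\psi\le\Big(\frac{\alpha^2}{16}+\frac\alpha8\Big)\psi<\frac\alpha4\,\psi .$$
Thus $U/\psi$ has no local maximum. Fix $R$ with $\cosh(\alpha R/4)=e$. It follows that there is a point $x_1$ at distance $R$ from $x$ with $h(x_1)\ge h(x)+1$.

Iterating, we obtain a broken geodesic through points $x_j$ with $h(x_j)\ge h(x)+j$. This curve is divergent. By \eqref{compare}, its $|d\varphi|$-length is at most a constant times $\sum_{j\ge0}e^{-c(h(x)+j)/\alpha}$. This proves that $\delta\asymp e^{-ch/\alpha}$.

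In particular $\delta$ is finite, so $\varphi$ is not affine on $\C$. If $\varphi(w)=e^w$ on $\C$, then $\delta=|\varphi'|$, and $\hat g=e^{2u}|dw|^2$ with $u$ bounded. But $u$ is strictly subharmonic, because $\hat g$ has negative curvature. This contradicts Liouville's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We have assigned to each complete $H$-graph a non-exceptional function $\varphi$, which is the Gauss map of its dual $c^2$-surface. By the uniqueness in Theorem \ref{th:LS} and by Theorem \ref{th:dual}, the graph is congruent to $\Sigma_\varphi$. On the other hand, the function assigned to $\Sigma_\varphi$ is $\varphi$, by construction. So the correspondence is bijective.

Item 1 is Proposition \ref{pro:delta}. Indeed, the identity map $\Sigma\to S$ is quasiconformal by \eqref{compare}, so it preserves the conformal type.

For item 2, note that both $\mathbf x$ and $G$ are local diffeomorphisms into $\Hy^2$. By \eqref{bounded}, one of them is proper if and only if the other one is. So the graph is entire if and only if $G$ is a diffeomorphism onto $\Hy^2$, that is, if and only if $\esc{dG}{dG}$ is complete. At a point where $Q_0\ge0$, formula \eqref{dG} reads
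$$\esc{dG}{dG}=\frac\sigma4\,\big|\cos\theta\,(dz-\ep\,d\zb)+i\sin\theta\,(dz+\ep\,d\zb)\big|^2 .$$
By \eqref{eigen}, the complex form $\frac{\sqrt\sigma}{2\alpha}(dz+\ep\,d\zb)$ is a positive orthonormal coframe for ${\rm I}$. Its composition with $B/c$ is $\frac{\sqrt\sigma}{2\alpha}(dz-\ep\,d\zb)$. Since $\alpha e^{i\theta}=2(H+i\tau)$, we conclude that
$$\esc{dG}{dG}=\frac{4}{c^2}\,{\rm I}\big((HB+c\tau J)\,\cdot\,,(HB+c\tau J)\,\cdot\,\big).$$
This finishes the proof.
\end{proof}

The metric in item 2 is a multiple of ${\rm III}$ when $\tau=0$, and a multiple of ${\rm I}$ when $H=0$. A surface of $\Hy^3$ with Gaussian curvature $-\alpha^2$ has $\det B=c^2$, and so it is locally strictly convex. This gives the following descriptions of the entire graphs.

\begin{cor}
Up to congruences on one side, and reparametrizations and positive isometries of $\Hy^3$ on the other:
\begin{enumerate}
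\item The entire minimal graphs of $\PSL$ correspond bijectively to the complete simply connected surfaces of Gaussian curvature $-4\tau^2$ immersed in $\Hy^3$, together with a value omitted by their hyperbolic Gauss map.
\item For $0<H<1/2$, the entire $H$-graphs of $\Hy^2\times\R$ correspond bijectively to the simply connected surfaces of Gaussian curvature $-4H^2$ immersed in $\Hy^3$ with complete third fundamental form, together with a value omitted by their hyperbolic Gauss map.
\end{enumerate}
\end{cor}

In case 2, Proposition \ref{pro:delta} says that the height of $\Sigma_\varphi$ is $-\frac{2H}{\sqrt{1-4H^2}}\log\delta$ up to a bounded error.

\section{Bounded slope, Scherk graphs and further results}\label{sec:further}

We will use two elementary facts about a locally univalent function. Bieberbach's inequality, applied to the local inverse, gives
\begin{equation}\label{bieb}
|\varphi''/\varphi'|\le4|\varphi'|/\delta .
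\end{equation}
In the other direction, suppose that $|\varphi''/\varphi'|\le1/t$ on the disk of radius $t$ about $w$. Then ${\rm Re}(\varphi'/\varphi'(w))>0$ there, so $\varphi$ is univalent on that disk. Koebe's theorem gives
\begin{equation}\label{koebe}
\delta(w)\ge t|\varphi'(w)|/4 .
\end{equation}

We also need to take limits. By Lemma \ref{lem:strict}, $|p|\le(|Q|+|A|^2)/\alpha\le2\lambda/\alpha$, so complete graphs have bounded second fundamental form. Given points $x_j$ in a complete graph, move them by congruences into a fixed compact set. A subsequence of the pointed surfaces then converges smoothly to a complete surface of mean curvature $H$ with $\nu\geq0$. Since $\nu$ is a Jacobi function, this limit is either a complete $H$-graph or a flat vertical cylinder over a complete curve of curvature $\pm2H$.

\begin{teo}\label{th:bloch}
The graph $\Sigma_\varphi$ satisfies $\inf\nu>0$ if and only if $S=\D$ and
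\begin{equation}\label{bloch}
\sup_{w\in\D}\,(1-|w|^2)\,|\varphi''(w)/\varphi'(w)|<\infty,
\end{equation}
that is, $\log\varphi'$ is a Bloch function. In that case $\Sigma_\varphi$ is entire.
\end{teo}

\begin{proof}
Assume \eqref{bloch}. By \eqref{koebe} and the Schwarz lemma, $\delta$ is comparable to $(1-|w|^2)|\varphi'|$. So $\Sigma_\varphi$ is bi-Lipschitz to the Poincar\'e disk, and the area of its balls grows exponentially with the radius, uniformly in the center. If $\nu(x_j)\to0$, the limit at the points $x_j$ would be flat, which is incompatible with this growth. Hence $\inf\nu>0$.

Assume now that $\inf\nu>0$. The metric pulled back by the projection lies between $\nu^2g$ and $g$. So it is complete, and $\mathbf x$ is a bi-Lipschitz diffeomorphism onto $\Hy^2$. In particular the graph is entire, $S=\D$, and $\mathbf x:S\to\Hy^2$ is quasiconformal. By Mori's theorem, $\mathbf x$ is uniformly continuous for the Poincar\'e metrics.

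By Proposition \ref{pro:delta}, there is then some $t>0$ such that every Poincar\'e disk of radius $t$ lies in the concentric ball of radius $\log2$ for the metric $|d\varphi|^2/\delta^2$. Since $\delta$ is $1$-Lipschitz for $|d\varphi|^2$, such a ball about $w$ lies in the flat disk of radius $\delta(w)$ about $w$, where $\varphi$ is univalent. Koebe's theorem gives $\delta\geq C^{-1}(1-|w|^2)|\varphi'|$, and \eqref{bloch} follows from \eqref{bieb}.
\end{proof}

Univalent functions satisfy \eqref{bloch}. So each simply connected domain $D\subsetneq\C$ determines an entire $H$-graph, and two domains give congruent graphs only if they are similar.

For the next theorem we recall two known results.
\begin{itemize}
\item[(a)] For a complete simply connected surface with $K\le0$, the following are equivalent: it has at most quadratic area growth; it has finite total curvature; it is conformally $\C$ with a conformal factor of at most polynomial growth \cite{Har,Hu1,Hu2}.
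\item[(b)] Let $G:\C\to\Hy^2$ be a harmonic map satisfying \eqref{dG}, where $\sigma|dz|^2$ is a complete solution of \eqref{sinh} and $Q$ is a polynomial of degree $j\ge1$. Then $G$ is a diffeomorphism onto the interior of an ideal geodesic polygon with $j+2$ vertices \cite{Wan,HTTW}.
\end{itemize}

\begin{teo}\label{th:scherk}
The following are equivalent:
\begin{enumerate}
\item $\Sigma_\varphi$ has at most quadratic intrinsic area growth;
\item $S=\C$ and $\log\varphi'$ is a polynomial, necessarily of degree at least $2$;
\item $\Sigma_\varphi$ is conformally $\C$ and $Q$ is a polynomial;
\item $\Sigma_\varphi$ is an ideal Scherk graph.
\end{enumerate}
In that case the graph has $\deg Q+2$ sides. Every other complete $H$-graph has infinite total curvature.
\end{teo}

\begin{proof}
By \eqref{compare}, condition 1 can be tested on $\hat g$ or on $\sigma|dz|^2$. Both metrics are complete and negatively curved.

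$1\Leftrightarrow2$. By (a) applied to $\hat g$ and by Proposition \ref{pro:delta}, condition 1 holds if and only if $S=\C$ and $|\varphi'|/\delta$ grows at most polynomially. By \eqref{bieb} and \eqref{koebe}, this happens if and only if $\varphi''/\varphi'$ is a polynomial.

$1\Rightarrow3$. Apply (a) to $\sigma|dz|^2$ and use $4|Q|<\sigma$.

$3\Rightarrow4$. The polynomial $Q$ is not zero, since $\C$ carries no complete conformal metric of curvature $-1/4$. It is not a nonzero constant either, since the uniqueness of complete solutions of \eqref{sinh} \cite{Wan,WaAu} would give $\ep\equiv1$. So (b) applies, with $j=\deg Q$.

By \eqref{bounded}, the domain $\Omega$ of the graph accumulates at infinity exactly at the $j+2$ vertices of $G(\Sigma)$. Each component of $\partial\Omega$ is a complete curve with two distinct ideal endpoints, and $\Omega$ lies on one side of it. So it joins two consecutive vertices. Each pair of consecutive vertices is joined by one such curve, since $\Omega$ does not accumulate on the arc between them, and by only one, since $j+2\ge3$. Thus $\Omega$ is an ideal polygon with $j+2$ sides.

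It remains to see that the boundary values alternate. The total curvature of $\sigma|dz|^2$ is minus the area of $G(\Sigma)$, which is finite. So any limit taken along a divergent sequence of $\Sigma$ has $\ep\equiv1$. By Lemma \ref{lem:strict}, it is a vertical cylinder.

Let $\gamma$ be a geodesic ending at a vertex $v$ of $\Omega$, and let $t$ be the signed distance to $\gamma$. Near $v$, the domain $\Omega$ lies in a strip $\{|t|\le C\}$, and each geodesic orthogonal to $\gamma$ meets it in a segment that joins the two sides at $v$. Take such segments $\beta_i$ tending to $v$, and arbitrary points $x_i$ of the graph over $\beta_i$. Translating along $\gamma$ and along the fibers, we obtain in the limit a cylinder over a complete curve of curvature $\pm2H$ that is contained in the strip. This curve has the same endpoints as $\gamma$, so it is a level curve of $t$. Therefore $|\esc{\eta^h}{\nabla t}|\to1$ uniformly on $\beta_i$.

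For large $i$, the height of the graph over a horizontal lift of $\beta_i$ has derivative $-\esc{\eta^h}{\nabla t}/\nu\neq0$. So this height is monotone, and it tends to opposite infinities at the two ends of $\beta_i$.

$4\Rightarrow1$. This is \cite[Theorem 4]{MaNe}.

Finally, a complete surface of finite total curvature has at most quadratic area growth \cite{Har}.
\end{proof}

An orientable complete stable $H$-surface that is parabolic is a vertical cylinder or is transversal to the fibers \cite{MPR}. Since graphs are stable, we obtain the following classification. It settles the subcritical case left open in \cite{Man}, for $(H,\tau)\ne(0,0)$.

\begin{cor}
The orientable, parabolic, complete, stable $H$-surfaces in $\Ek$ are the vertical cylinders and the graphs $\Sigma_\varphi$ with $S=\C$. Those of at most quadratic area growth are the vertical cylinders and the ideal Scherk graphs.
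\end{cor}

We close by comparing our classification with the critical one in \cite{FeMi2}. Let $Q\,dz^2$ be holomorphic on $\Sigma=\D$, or holomorphic and nonconstant on $\Sigma=\C$. By \cite{Wan,WaAu}, equation \eqref{sinh} has a unique complete solution, and it satisfies $\ep<1$. Through \eqref{struct}, \eqref{dict} and \eqref{bonnet}, it determines a $c^2$-surface up to isometries. Let $\varphi_Q:\Sigma\to\overline\C$ be its hyperbolic Gauss map. Theorem \ref{th:dual} and Lemmas \ref{lem:omit} and \ref{lem:strict} give:

\begin{cor}
Up to congruence, the conformal immersions $X:\Sigma\to\Ek$ that are complete $H$-graphs with Abresch--Rosenberg differential $Q\,dz^2$ correspond bijectively to the points of $\overline\C\setminus\varphi_Q(\Sigma)$.
\end{cor}

So the two free parameters of the critical case are replaced by the choice of an omitted value. For $Q=0$ on $\D$, the omitted values form a closed round disk. For a polynomial $Q$ of odd degree there are none, because an ideal Scherk graph has an even number of sides. It would be interesting to express the criterion in item 2 of Theorem \ref{th:main} directly in terms of $\varphi$, beyond the cases covered by Theorems \ref{th:bloch} and \ref{th:scherk}.

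\end{document}
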